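\documentclass[a4paper,11pt]{amsart}

\usepackage{enumerate, mathrsfs}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[height=22.5cm, width=15.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}


\begin{document}

\title[Reductions of arbitrary complex homogeneous manifolds]
{The holomorphic and meromorphic reductions of arbitrary complex homogeneous manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=G/H$ be the quotient of a connected complex Lie group by a closed complex subgroup.
With no assumption on the structure of $G$ and no convexity assumption on $X$, we prove that $X$ is holomorphically
separable as soon as it carries a strictly plurisubharmonic function, and that every positive line bundle on $X$ is ample.
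It follows that the holomorphic reduction of $X$ is obtained by iterating the Hirschowitz annihilator and has connected fibers.
Moreover, every effective divisor is the pull back of an ample divisor under a homogeneous fibration, and the base of the
meromorphic reduction immerses injectively into a projective space.
An example shows that the base of the holomorphic reduction need not be an orbit in any Stein space.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $G$ is a connected complex Lie group, $H$ is a closed complex subgroup, and $X:=G/H$ has dimension $n\ge1$.
The elements $g\in G$ such that no holomorphic function distinguishes $gH$ from $eH$ form a closed complex subgroup $J\supset H$,
and $G/H\to G/J$ is the \textbf{holomorphic reduction} of $X$ \cite{GH78}.
Its base is holomorphically separable and carries all holomorphic functions of $X$.
The first problem of function theory on $X$ is to find $J$, and in particular to decide when $J=H$.

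\medskip
A great deal is known when the group is special.
The base $G/J$ is Stein if $X$ is a group \cite{MM60}, a nilmanifold \cite{GH78} or a solvmanifold \cite{HO86},
and it is quasi-affine if $G$ is reductive \cite{BO73}.
Plurisubharmonic functions invariant under a real form were studied in \cite{Loe85}, and those on quotients of semisimple groups in \cite{BeO88}.
For general $G$ there is a theory when $X$ is \textbf{pseudoconvex}, that is, has a continuous plurisubharmonic exhaustion.
It starts with Hirschowitz \cite{Hir75}, continues in \cite{GMO13}, and culminates in Gilligan's theorem \cite{Gil26}
that $G/J$ is then Stein and $\mathcal O(J/H)=\mathbb C$.
However, most homogeneous manifolds are not pseudoconvex; $\mathbb C^2\setminus\{0\}$ is already an example.
For arbitrary $G/H$ it does not seem to have been known even whether $J/H$ is connected.

\medskip
The aim of this paper is to treat all $G/H$.
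Let $\mathscr P(X)$ be the set of continuous plurisubharmonic functions on $X$.
Following \cite{GMO13,Gil26}, the \textbf{Hirschowitz annihilator} is the connected subgroup $\mathcal A$ of $G$ with Lie algebra
\[
   \mathfrak a\;:=\;\{\ \xi\in\mathfrak g\ |\ \mbox{every }\varphi\in\mathscr P(X)\mbox{ is constant on }\exp(\mathbb C\xi)\cdot eH\ \}.
\]
We write $H^+$ for the smallest closed complex subgroup of $G$ containing $\mathcal A$ and $H$.

\begin{thm}\label{main}
For every complex homogeneous manifold $X=G/H$ the following are equivalent:
\begin{enumerate}[\rm(1)]
\item $X$ is holomorphically separable;
\item $X$ carries a smooth strictly plurisubharmonic function;
\item $\mathcal A=H^0$.
\end{enumerate}
When they hold, every compact subset of $X$ has the same hull with respect to $\mathcal O(X)$ as with respect to $\mathscr P(X)$.
Whether or not they hold, the chain $H\subset H^+\subset (H^+)^+\subset\cdots$ reaches $J$ after at most $n$ steps, and $J/H$ is connected.
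\end{thm}

In particular, $X$ is holomorphically separable whenever its holomorphic functions separate points locally,
and every covering of a holomorphically separable $G/H$ is holomorphically separable.
For pseudoconvex $X$ the equivalence of (1)--(3) is contained in \cite{Hir75} and \cite[Lemma 3.3]{GMO13}.
It is essential that the group be complex.
The universal covering of $\mathbb C^2\setminus\mathbb R^2$ is homogeneous under a real Lie group and satisfies (2).
Yet all its holomorphic functions come from $\mathbb C^2$, by Bochner's theorem for the tube over a plane sector of angle $3\pi/2$.

\medskip
The second result is a Kodaira embedding theorem.
A line bundle is \textbf{positive} if it has a smooth Hermitian metric with positive definite curvature.
We call it \textbf{very ample} if its global sections take arbitrary values at any two distinct points and arbitrary $1$-jets at any point,
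and \textbf{ample} if all its sufficiently high powers are very ample.
On general non-compact manifolds, even pseudoconvex ones, positive bundles need not be ample \cite{Ohs79}.

\begin{thm}\label{kodaira}
Let $X=G/H$ be any complex homogeneous manifold of dimension $n$.
\begin{enumerate}[\rm(a)]
\item Every positive holomorphic line bundle on $X$ is ample.
\item Every effective divisor $D\neq0$ on $X$ is the pull back of an ample divisor $D'$ under a homogeneous fibration $G/H\to G/I$ with connected fibers.
The bundle $\mathcal O(kD')$ is generated by global sections for $k\ge2n+2$ and is very ample for $k\ge4n+2$.
\end{enumerate}
\end{thm}

\begin{cor}\label{mero}
There is a closed complex subgroup $M\supset H$ with $M/H$ connected such that $G/M$ immerses injectively into a projective space,
and all meromorphic functions and all analytic hypersurfaces on $X$ are pulled back from $G/M$.
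Furthermore, the following are equivalent:
\begin{enumerate}[\rm(1)]
\item there is an injective holomorphic immersion $X\to\mathbb P_{2n+1}$;
\item the meromorphic functions on $X$ separate points;
\item the analytic hypersurfaces in $X$ separate points;
\item $X$ carries a positive line bundle.
\end{enumerate}
\end{cor}

Thus the meromorphic reduction and the hypersurface reduction of $G/H$ always coincide.
For compact $X$ this is the theorem of Grauert and Remmert \cite{GR62}.
Invariant hypersurfaces were analyzed for semisimple groups in \cite{HM83,BeO88} and for solvable groups in \cite{OR88}.
For Cousin groups Theorem \ref{kodaira}(a) is due to Takayama \cite{Tak98}, with a sharp exponent.

\medskip
In the solvable, the reductive and the pseudoconvex case, the base of the holomorphic reduction is an open orbit in a Stein space on which $G$ acts.
One might hope to describe $J$ in this way in general, and so avoid plurisubharmonic functions.
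Our last result shows that this cannot be done.

\begin{thm}\label{example}
The group $G=SL(2,\mathbb C)\ltimes\mathbb C^2$ has a discrete subgroup $\Gamma$, contained in a three-dimensional unipotent subgroup $N$,
with the following properties.
The manifold $G/\Gamma$ is holomorphically separable.
If $G$ acts by biholomorphic maps on a reduced Stein space $Z$ of finite dimension, then every equivariant holomorphic map $G/\Gamma\to Z$
factors through $G/N\cong\mathbb C^2\setminus\{0\}$.
\end{thm}

Several ideas below come from earlier work.
Iterating the annihilator is the scheme used in \cite{GMO13,Gil26} for pseudoconvex $X$.
Smoothing by convolution over $G$ is a standard device, see \cite{BeO88,OR88}.
Solving $\bar\partial$ on a covering and descending by Poincar\'e series is a method of \cite{Gro91,Kol95,NR98}.
What makes it work on every $G/H$ are Lemmas \ref{cover} and \ref{move}.
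Holomorphic separability for discrete isotropy is the subject of \cite{Oe92}.
We have not had access to that paper, and so we claim no priority for the equivalence of (1) and (2) in Theorem \ref{main} when $H$ is discrete,
nor for the mere existence of a separable $G/\Gamma$ that is not Stein.

\medskip
Section 2 contains the tools.
The theorems are proved in Section 3, which opens with an outline of the argument.

\section{Technical Preparations}

Replacing $G$ by its universal covering and $H$ by its preimage changes none of the assertions, so we assume that $G$ is simply connected.
Functions on $X$ are identified with right $H$-invariant functions on $G$, and $\xi\in\mathfrak g$ is regarded as a left invariant holomorphic vector field on $G$.
Thus $\xi\bar\xi\varphi(g)$ is the value of $\partial_z\partial_{\bar z}\,\varphi(g\exp z\xi)$ at $z=0$.

\subsection{The Hirschowitz annihilator}\label{ann}

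Let $P$ be the set of $p\in G$ with $\varphi(p)=\varphi(e)$ for all $\varphi\in\mathscr P(X)$.
As $\mathscr P(X)$ is stable under left translations, $p\in P$ if and only if all these functions are invariant under right translation by $p$.
So $P$ is a closed real subgroup containing $H$, and $\mathfrak a=\mathfrak p\cap i\mathfrak p$.
Consequently $\mathfrak a$ is a complex subalgebra that contains $\mathfrak h$ and is normalized by $H$.
Real and imaginary parts of holomorphic functions lie in $\mathscr P(X)$, whence $P\subset J$ and
\begin{equation}\label{inJ}
      H\;\subset\;\mathcal AH\;\subset\;H^+\;\subset\;J .
\end{equation}

\subsection{The universal covering}

We use Chevalley's theorem \cite[Corollary 7.9]{Bor91} in the following form.
If $B$ is a connected complex Lie subgroup of $GL(V)$ with Zariski closure $\overline B$, then the commutator group $B'$ is algebraic and equals $\overline B{}'$.

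\begin{lemma}\label{linear}
The group $G$ is isomorphic to a closed complex subgroup of some $GL(V)$, and every holomorphic line bundle on $G$ is trivial.
\end{lemma}

\begin{proof}
A simply connected complex Lie group has a faithful holomorphic representation $\rho$ \cite[Chapter 4]{Lee02}.
The group $\rho(G')$ is algebraic, so $\rho|_{G'}$ is proper.
The quotient $G/G'$ is a vector group, and $\alpha:G\to G/G'$ has a continuous section $\tau$.
Suppose $\rho(g_k)$ and $\alpha(g_k)$ converge.
Writing $g_k=\tau(\alpha(g_k))\,g_k'$ with $g_k'\in G'$, we see that $\rho(g_k')$ converges, hence so do $g_k'$ and $g_k$.
Therefore the direct sum of $\rho$ and a faithful unipotent algebraic representation of $G/G'$ is a closed embedding.
In particular $G$ is Stein.
Since $\pi_1(G)=\pi_2(G)=0$, we get $H^1(G,\mathcal O^*)=H^2(G,\mathbb Z)=0$.
\end{proof}

Let $q:\widetilde X:=G/H^0\to X$ be the natural covering.

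\begin{lemma}\label{cover}
There is a proper analytic subset of $\widetilde X$ whose complement $\Omega$ has a smooth plurisubharmonic exhaustion function.
\end{lemma}

\begin{proof}
Embed $G\subset GL(V)$ as in Lemma \ref{linear}, and let $B$ be the Zariski closure of $H^0$.
Since $B'\subset H^0$, the quotient $C:=B/H^0$ is a connected abelian complex Lie group, and
\[
    \pi:GL(V)/H^0\;\longrightarrow\;GL(V)/B
\]
is a holomorphic principal $C$-bundle over a smooth algebraic variety.
Let $Y$ be an affine Zariski open neighbourhood of the base point, and put $Q:=\pi^{-1}(Y)$ and $\Omega:=Q\cap\widetilde X$.
The complement of $\Omega$ in $\widetilde X$ is a proper analytic subset, and $\Omega$ is a closed submanifold of $Q$.
It is thus enough to find a smooth plurisubharmonic exhaustion of $Q$.

\medskip
Write $C=\mathbb C^m/\Lambda$.
Dividing by the real span of $\Lambda$ gives a proper homomorphism $(\ell_1,\dots,\ell_r):C\to\mathbb R^r$ with pluriharmonic components.
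A partition of unity on $Y$ yields smooth real functions $u_\nu$ on $Q$ with $u_\nu(xc)=u_\nu(x)+\ell_\nu(c)$ for $c\in C$.
In a local holomorphic trivialization $u_\nu$ is the sum of $\ell_\nu$ and a function on the base.
Hence $i\partial\bar\partial u_\nu=\pi^*\eta_\nu$ for a smooth real $(1,1)$-form $\eta_\nu$ on $Y$.
As $Y$ is Stein, it has a smooth exhaustion $\varrho\ge0$ with $i\partial\bar\partial\varrho\pm\eta_\nu\ge0$ for all $\nu$ and $i\partial\bar\partial\varrho\ge0$.
Then
\[
    \varrho\circ\pi+\sum_\nu\bigl(e^{\varrho\circ\pi+u_\nu}+e^{\varrho\circ\pi-u_\nu}\bigr)
\]
is plurisubharmonic.
It is an exhaustion, because $(\pi,u_1,\dots,u_r):Q\to Y\times\mathbb R^r$ is proper.
\end{proof}

\subsection{Weights and their translates}

Let $L$ be a holomorphic line bundle on $X$.
By Lemma \ref{linear} it is given by a holomorphic factor of automorphy $j:G\times H\to\mathbb C^*$,
and its sections are the holomorphic functions on $G$ with $s(gh)=j(g,h)s(g)$.
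For the trivial bundle we always take $j=1$.

\begin{definition}
A \textbf{weight of degree $d$} for $L$, where $d>0$ is real, is a locally integrable function $\varphi:G\to[-\infty,\infty)$ with
\[
     \varphi(gh)\;=\;\varphi(g)+d\,\log|j(g,h)|^2\qquad(g\in G,\ h\in H).
\]
\end{definition}

A weight of integer degree $k$ is the same thing as a possibly singular metric $|s|^2e^{-\varphi}$ on $L^k$.
Composing a weight with local holomorphic sections of $G\to X$ gives local functions on $X$ that are well defined up to pluriharmonic terms.
We describe local properties of weights in terms of these functions.
In particular, $i\partial\bar\partial\varphi$ descends to the \textbf{curvature} of $\varphi$, a current on $X$,
which is semipositive when $\varphi$ is plurisubharmonic on $G$.
The difference of two smooth weights of equal degree is a function on $X$.

\begin{lemma}\label{smooth}
Every plurisubharmonic weight $\varphi$ is a limit in $L^1_{\rm loc}(G)$ of smooth plurisubharmonic weights of the same degree.
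The convergence is locally uniform if $\varphi$ is finite and continuous.
\end{lemma}

\begin{proof}
Let $\chi_\delta\ge0$ be smooth radial functions on $\mathfrak g$ with integral one whose supports shrink to $0$, and put
\[
     \varphi_\delta(g)\;:=\;\int_{\mathfrak g}\varphi(\exp(\eta)g)\,\chi_\delta(\eta)\,d\eta .
\]
For small $\delta$ this is the convolution of $\varphi$ with a smooth approximate identity on $G$.
So it is smooth and plurisubharmonic, and it converges as stated.
The function $\eta\mapsto\log|j(\exp(\eta)g,h)|^2$ is pluriharmonic, and its mean value property shows that $\varphi_\delta$ is a weight of the same degree as $\varphi$.
\end{proof}

The bundle $L$ need not be isomorphic to its translates, so a translate of a weight for $L$ is in general not a weight for $L$.
The next lemma repairs this at an arbitrarily small cost in degree.
It plays the role that the theorem of the square has for abelian varieties.

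\begin{lemma}[Translation Lemma]\label{move}
Suppose $L$ has a smooth plurisubharmonic weight $\varphi_0$ of degree one.
For every $a\in G$ and $\varepsilon>0$ there is a smooth plurisubharmonic function $\sigma$ on $G$ such that
\[
      g\;\longmapsto\;\psi(ag)+\sigma(g)
\]
is a weight of degree $1+\varepsilon$ whenever $\psi$ is a weight of degree one.
\end{lemma}

\begin{proof}
Write $a=\exp(\xi_1)\cdots\exp(\xi_m)$ and put $c(z):=\exp(z\xi_1)\cdots\exp(z\xi_m)$.
This is a holomorphic map $\mathbb C\to G$ with $c(0)=e$ and $c(1)=a$.
Choose $R>1$ with $(R+1)/(R-1)\le1+\varepsilon$.
The Poisson kernel $\kappa(t):=(R^2-1)/|Re^{it}-1|^2$ is at most $(R+1)/(R-1)$, and so
\[
     d\nu\;:=\;\bigl(1+\varepsilon-\kappa(t)\bigr)\,\frac{dt}{2\pi}
\]
is a positive measure on $[0,2\pi]$.
Every harmonic function $u$ on $\mathbb C$ satisfies
\begin{equation}\label{harnack}
     u(1)+\int u(Re^{it})\,d\nu(t)\;=\;(1+\varepsilon)\,u(0).
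\end{equation}
The function $\sigma(g):=\int\varphi_0(c(Re^{it})g)\,d\nu(t)$ is smooth and plurisubharmonic.
When $g$ is replaced by $gh$, the sum $\psi(ag)+\sigma(g)$ increases by the left side of (\ref{harnack}) for the harmonic function
$u(z)=\log|j(c(z)g,h)|^2$.
Since $u(0)=\log|j(g,h)|^2$, this proves the lemma.
\end{proof}

\begin{lemma}\label{positive}
Suppose that for every $\xi\in\mathfrak g\setminus\mathfrak h$ there is a plurisubharmonic weight $\psi$ of degree one for $L$
such that the distribution $\xi\bar\xi\psi$ is not zero. Then $L$ is positive.
\end{lemma}

\begin{proof}
By Lemma \ref{smooth} we may take these weights to be smooth; let $\varphi_0$ be one of them.
Every non-zero tangent vector of $X$ is the image of some $\xi\notin\mathfrak h$ at some $g\in G$.
Choose $\psi$ and $g_1$ with $\xi\bar\xi\psi(g_1)>0$, and apply Lemma \ref{move} with $a=g_1g^{-1}$ and $\varepsilon=1$.
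Then $\frac12(\psi(a\,\cdot)+\sigma)$ is a smooth plurisubharmonic weight of degree one whose curvature is positive on the given vector,
and so on all nearby vectors.
Countably many such weights $\varphi_1,\varphi_2,\dots$ account for all non-zero tangent vectors.
Choose $\varepsilon_k>0$ with $\sum\varepsilon_k\le1$, so small that $\sum\varepsilon_k(\varphi_k-\varphi_0)$ converges in $\mathcal C^\infty(X)$.
Adding $\varphi_0$ to this series gives a smooth weight of degree one with positive definite curvature.
\end{proof}

\subsection{Existence of sections}

We need the following form of the $L^2$ existence theorem, see \cite[Th\'eor\`eme 5.1]{Dem82} and \cite[Corollary 5.3]{Dem12}.

\medskip\noindent\textbf{(D)}
\emph{Let $(\Omega,\omega)$ be an $n$-dimensional K\"ahler manifold, not necessarily complete, that has a smooth plurisubharmonic exhaustion.
Let $F$ be a holomorphic line bundle with a possibly singular Hermitian metric whose curvature current is $\ge\delta\omega$ for some $\delta>0$.
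For every square integrable $\bar\partial$-closed $F$-valued $(n,1)$-form $\beta$ there is an $F$-valued $(n,0)$-form $u$ with
$\bar\partial u=\beta$ and $\|u\|^2\le\delta^{-1}\|\beta\|^2$.}

\begin{definition}
A \textbf{pole weight} at $x\in X$ is a plurisubharmonic weight $\psi$ that is finite and continuous on $X\setminus\{x\}$ and satisfies
$\psi\le\log\|z\|^2+O(1)$ near $x$, where $z$ are local coordinates centered at $x$.
\end{definition}

\begin{proposition}\label{jets}
Let $L$ be a positive line bundle on $X$ and $\Sigma\subset X$ a finite set.
Assume that there is a pole weight of degree at most $d$ at each point of $\Sigma$.
Let $r\ge0$ and $k_0>|\Sigma|(n+r)d$ be integers.
Then for every $k\ge2k_0$ the global sections of $L^k$ take arbitrarily prescribed $r$-jets at the points of $\Sigma$.
\end{proposition}

\begin{proof}
Let $\varphi_0$ be a smooth weight of degree one whose curvature $\omega$ is a K\"ahler form.
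For $x\in\Sigma$ let $\psi_x$ be a pole weight at $x$ of degree $d_x\le d$, and choose a point $\tilde x\in q^{-1}(x)$.

\medskip
\emph{Step 1: Sections on the covering.}
Let $l\ge k_0$ be an integer.
Then $\delta:=l-(n+r)\sum d_x$ is positive, and
\[
     \Psi\;:=\;(n+r)\sum_{x\in\Sigma}\psi_x+\delta\varphi_0
\]
is a weight of degree $l$ with curvature $\ge\delta\omega$.
The vector fields from $\mathfrak g$ span the tangent bundle of $X$.
So $K_X^{-1}$ is generated by global sections and has a smooth metric of semipositive curvature; let $dV$ be the corresponding volume form.
Sections of $q^*L^l$ are $(n,0)$-forms with values in $F:=q^*(L^l\otimes K_X^{-1})$, and as such have squared norm $\int|s|^2e^{-\Psi}dV$.
The curvature of $F$ is $\ge\delta q^*\omega$, so (D) applies on the set $\Omega$ of Lemma \ref{cover}.

\medskip
Prescribe $r$-jets of $q^*L^l$ at the points $\tilde x$.
By cutting off local representatives we get a smooth section $v$ with compact support in $\widetilde X$ that is holomorphic near $q^{-1}(\Sigma)$,
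has the prescribed jets at the $\tilde x$, and vanishes near all other points of $q^{-1}(\Sigma)$.
The form $\bar\partial v$ has compact support disjoint from the poles of $\Psi$, so it is square integrable.
By (D) there is a section $u$ on $\Omega$ with $\bar\partial u=\bar\partial v$ and
\begin{equation}\label{est}
     \int_\Omega|u|^2e^{-\Psi}dV\;\le\;\delta^{-1}\|\bar\partial v\|^2\;<\;\infty .
\end{equation}
Now $s:=v-u$ is holomorphic on $\Omega$.
Since $\Psi$ is locally bounded above, $s$ is locally square integrable on $\widetilde X$, and therefore extends holomorphically across the analytic set $\widetilde X\setminus\Omega$.
Near each point of $q^{-1}(\Sigma)$ the section $u=v-s$ is then holomorphic, and $|u|^2\|z\|^{-2(n+r)}$ is integrable.
This forces the $r$-jet of $u$ to vanish.
Thus $s$ has the prescribed $r$-jets at the $\tilde x$ and zero $r$-jets at the other points of $q^{-1}(\Sigma)$.

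\medskip
Let $U\subset X$ be a small coordinate ball over whose closure $L$ is trivialized, and let $s_\mu\in\mathcal O(U)$ be the restrictions of $s$ to the sheets of $q^{-1}(U)$.
As $\Psi$ is bounded above on $U$ and $v$ has compact support, (\ref{est}) gives
\begin{equation}\label{sheets}
     \sum_\mu\int_U|s_\mu|^2\,dV\;<\;\infty .
\end{equation}

\medskip
\emph{Step 2: Descent to $X$.}
Write $k=l'+l''$ with $l',l''\ge k_0$.
Given $r$-jets of $L^k$ on $\Sigma$, factor each as a product of a jet of $L^{l'}$ and a jet of $L^{l''}$.
Let $s'$ and $s''$ be the sections that Step 1 provides for these factors, and put
\[
     {\rm Tr}(s's'')(x)\;:=\;\sum_{y\in q^{-1}(x)}s'(y)s''(y)\;\in\;L^k_x .
\]
By (\ref{sheets}) and the Cauchy--Schwarz inequality, this series of holomorphic functions converges absolutely in $L^1(U)$ for every $U$ as above.
So it converges locally uniformly with all derivatives and defines a holomorphic section of $L^k$ on $X$.
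At $x\in\Sigma$ only the sheet through $\tilde x$ contributes to the $r$-jet, which is therefore the prescribed one.
\end{proof}

\subsection{Maps to projective space}

For completeness we recall the usual general position argument.

\begin{lemma}\label{whitney}
If $L$ is very ample, then some $2n+2$ of its sections define an injective holomorphic immersion $X\to\mathbb P_{2n+1}$.
\end{lemma}

\begin{proof}
Let $E$ be the Fr\'echet space $H^0(X,L)$ and let $K\subset X$ be compact.
The tuples in $E^{2n+2}$ that have no common zero on $K$ and define a map that is injective and immersive on $K$ form an open set.
By Baire's theorem it suffices to show that this set is dense.
Choose a finite dimensional subspace $E_0\subset E$ that realizes all pairs of values and all $1$-jets on a neighbourhood of $K$, and fix $s\in E^{2n+2}$.
In the affine space $s+E_0^{2n+2}$, failure at a given point, pair of points, or tangent direction is a condition of codimension at least $2n+1$.
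These conditions depend on at most $2n$ complex parameters.
So the bad tuples have measure zero in that space.
\end{proof}

\section{Proof of the main results}

\subsection{Formulation of the strategy of the proof}

Proposition \ref{jets} produces sections from two ingredients: a positive weight, and pole weights.
In each case we first find these at a single point, and then carry them to every other point by the Translation Lemma.
This gives Theorem \ref{kodaira}(a), and its special case for the trivial bundle is the main implication of Theorem \ref{main}.
For a divisor $D$ we first divide out the directions in which $D$ is invariant.
After that, $n$ translates of $D$ cross normally at any given point, and these supply pole weights of degree close to one.
The example of Theorem \ref{example} is treated last.

\subsection{Positive line bundles}

\begin{proof}[Proof of Theorem \ref{kodaira}(a)]
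Let $\varphi_0$ be a smooth weight of degree one with positive definite curvature.
Let $z$ be coordinates centered at a point $x_0$, and let $\chi$ be a cut-off function in this chart that equals one near $x_0$.
For large $m$ the weight $\psi:=\varphi_0+m^{-1}\chi\log\|z\|^2$ is plurisubharmonic.
Given $x\in X$, choose $a\in G$ with $ax=x_0$ and apply Lemma \ref{move} with $\varepsilon=1$.
Then $m\,(\psi(a\,\cdot)+\sigma)$ is a pole weight at $x$ of degree $2m$, and this degree does not depend on $x$.
Now use Proposition \ref{jets} with $|\Sigma|=2$, $r=0$ and with $|\Sigma|=1$, $r=1$.
Since $n+1\le2n$, it shows that $L^k$ is very ample for all $k\ge2(4mn+1)$.
\end{proof}

\subsection{The holomorphic reduction}

\begin{proof}[Proof of Theorem \ref{main}]
The implication (1)$\Rightarrow$(3) follows from (\ref{inJ}).

\medskip
Assume (3), and let $\xi\in\mathfrak g\setminus\mathfrak h$.
Some $\varphi\in\mathscr P(X)$ is not constant on $\exp(\mathbb C\xi)$, and by Lemma \ref{smooth} we may take $\varphi$ smooth.
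Then $\xi\bar\xi e^\varphi\ge e^\varphi|\xi\varphi|^2$ does not vanish identically.
By Lemma \ref{positive} the trivial bundle is positive, which is (2).

\medskip
If (2) holds, then the trivial bundle is positive, and so some power of it is very ample by Theorem \ref{kodaira}(a).
That power is again trivial, which gives (1).

\medskip
\emph{Hulls.}
Assume (1)--(3), and let $K\subset X$ be compact.
The $\mathscr P(X)$-hull of $K$ lies in its $\mathcal O(X)$-hull.
For the converse, suppose $x$ is not in the $\mathscr P(X)$-hull, and choose $\varrho\in\mathscr P(X)$ with $\varrho(x)>0$ and $\varrho<-1$ on $K$.
Carry out Step 1 of the proof of Proposition \ref{jets} for the trivial bundle, with $\Sigma=\{x\}$, $r=0$ and prescribed value $1$.
Take $v$ supported in $\{\varrho\circ q>0\}$, and replace $\Psi$ by $\Psi+m\varrho$ for $m=1,2,\dots$.
The right side of (\ref{est}) is then bounded by a constant $C$ independent of $m$.
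Over $W:=\{\varrho<-1\}$ the section $v$ vanishes, so the resulting holomorphic functions $s_m$ satisfy
\[
     \int_{q^{-1}(W)}|s_m|^2e^{-\Psi}dV\;\le\;Ce^{-m}.
\]
Hence $f_m:={\rm Tr}(s_m^2)\in\mathcal O(X)$ tends to $0$ in $L^1_{\rm loc}(W)$, and so uniformly on $K$.
As $f_m(x)=1$, the point $x$ is not in the $\mathcal O(X)$-hull of $K$.

\medskip
\emph{The group $J$.}
Now let $X$ be arbitrary, and put $H_0:=H$ and $H_{k+1}:=H_k^+$.
If $H_k\subset J$, then $G/H_k\to G/J$ is the holomorphic reduction of $G/H_k$, and (\ref{inJ}) gives $H_{k+1}\subset J$.
So all $H_k$ lie in $J$.
If $H_k\ne J$, then $G/H_k$ is not holomorphically separable, so it violates (3) and $\dim H_{k+1}>\dim H_k$.
Therefore $H_k=J$ for some $k\le n$.

\medskip
Finally, $J^0H$ is an open subgroup of $J$, and $G/J^0H\to G/J$ is a covering.
The base has a strictly plurisubharmonic function, hence so does $G/J^0H$, which is consequently holomorphically separable.
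Its holomorphic functions pull back to $X$, so $J\subset J^0H$.
This means that $J/H$ is connected.
\end{proof}

\begin{remark}
More than one step may be needed.
Let $|\lambda|=2$, where $\lambda/2$ is not a root of unity, and let $X$ be the quotient of $(\mathbb C^2\setminus\{0\})\times\mathbb C^*$
by the group generated by $(v,t)\mapsto(2v,\lambda t)$.
It is homogeneous under $G=GL(2,\mathbb C)\times\mathbb C^*$.
No non-constant monomial is invariant, so $\mathcal O(X)=\mathbb C$ and $J=G$.
But $\|v/t\|^2\in\mathscr P(X)$, and any holomorphic curve on which this function is constant lies in a fiber of $X\to\mathbb P_1$.
Thus $H^+$ stabilizes a fiber, and $H^+\neq J$.
\end{remark}

\subsection{Divisors and the meromorphic reduction}

Let $D\ne0$ be an effective divisor on $X$.
Its preimage in $G$ is the divisor of some $\theta\in\mathcal O(G)$, by Lemma \ref{linear}.
Put $\Theta:=\{\theta=0\}$, and let $\mathfrak i_D$ be the Lie algebra of the closed group $G_D:=\{g\in G\ |\ \Theta g=\Theta\}$.
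We claim that
\begin{equation}\label{stab}
     \mathfrak i_D\;=\;\{\ \xi\in\mathfrak g\ |\ \xi\mbox{ is tangent to }\Theta\mbox{ at all regular points of }\Theta\ \}.
\end{equation}
The inclusion $\subset$ is clear.
If $\xi$ belongs to the right side and $b\in\Theta$ is regular, then the entire function $z\mapsto\theta(b\exp z\xi)$ vanishes near $0$ and hence everywhere.
By continuity the same is true for all $b\in\Theta$, which proves (\ref{stab}).
In particular $\mathfrak i_D$ is complex.
So $I:=G_D^0H$, being an open subgroup of $G_D$, is a closed complex subgroup of $G$, and $I/H$ is connected.
The connected group $G_D^0$ preserves every irreducible component of $\Theta$.
Hence the divisor of $\theta$ is right $I$-invariant, and $D$ is the pull back of an effective divisor $D'$ on $G/I$.

\begin{proof}[Proof of Theorem \ref{kodaira}(b)]
Since $1\le\dim G/I\le n$, we may replace $H$ by $I$ and $D$ by $D'$.
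Then $\mathfrak i_D=\mathfrak h$.
The bundle $L:=\mathcal O(D)$ has the factor of automorphy $\theta(gh)/\theta(g)$, and $\log|\theta|^2$ is a plurisubharmonic weight of degree one.

\medskip
Let $\xi\notin\mathfrak h$.
By (\ref{stab}) there is a regular point of $\Theta$ at which $\xi$ is transverse to $\Theta$.
Near this point $\xi\bar\xi\log|\theta|^2$ is a non-zero measure, by the Poincar\'e--Lelong formula.
So $L$ is positive by Lemma \ref{positive}.
Fix a smooth weight $\varphi_0$ of degree one with positive definite curvature.

\medskip
For regular points $b\in\Theta$ the hyperplanes $T_e(b^{-1}\Theta)\subset\mathfrak g$ have intersection $\mathfrak h$, again by (\ref{stab}).
Choose $n$ such points $b_1,\dots,b_n$ whose hyperplanes already have this intersection.
Given $x=g_0H$, put $a_\nu:=b_\nu g_0^{-1}$.
The supports of the translates $a_\nu^{-1}D$ are smooth at $x$ and cross normally there.
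Fix $\varepsilon>0$, and let $\sigma_\nu$ be the function of Lemma \ref{move} for $a_\nu$ and $\varepsilon$.
Then
\[
     \psi'(g)\;:=\;\log\sum_{\nu=1}^n|\theta(a_\nu g)|^2e^{\sigma_\nu(g)}
\]
is a plurisubharmonic weight of degree $1+\varepsilon$, continuous with values in $[-\infty,\infty)$.
It has an isolated pole at $x$, where $\psi'\le\log\|z\|^2+O(1)$.

\medskip
To remove the other poles, take a small ball $U$ around $x$ whose closure contains none of them.
Choose $C$ so large that $\psi'>(1+\varepsilon)\varphi_0-C$ near $\partial U$.
The weight that equals $\psi'$ on $U$ and $\max(\psi',(1+\varepsilon)\varphi_0-C)$ outside $U$ is a pole weight at $x$ of degree $1+\varepsilon$.

\medskip
As $x$ and $\varepsilon$ are arbitrary, Proposition \ref{jets} applies with $k_0=|\Sigma|(n+r)+1$.
Taking $|\Sigma|=1$ and $r=0$ shows that $L^k$ is generated by global sections for $k\ge2n+2$.
Taking $|\Sigma|=2$, $r=0$ and $|\Sigma|=1$, $r=1$ shows that it is very ample for $k\ge4n+2$.
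\end{proof}

\begin{proof}[Proof of Corollary \ref{mero}]
If $X$ contains no hypersurface, then its meromorphic functions are constant, and we put $M:=G$.
Otherwise let $\mathfrak m$ be the intersection of the algebras $\mathfrak i_D$ over all hypersurfaces $D\subset X$.
It is the intersection of finitely many of them, say those of $D_1,\dots,D_m$.
By (\ref{stab}) the divisor $D_0:=D_1+\dots+D_m$ satisfies $\mathfrak i_{D_0}=\mathfrak m$.
Put $M:=G_{D_0}^0H$.
Then $M/H$ is connected, and $G/M$ immerses injectively into a projective space by Theorem \ref{kodaira}(b) and Lemma \ref{whitney}.
The preimage in $G$ of any hypersurface of $X$ is right invariant under $M^0$ and $H$, hence under $M$.
This applies to the level sets of a meromorphic function on $X$, so that function is right $M$-invariant as well.

\medskip
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are immediate.
If (3) holds, then $M=H$, and we saw above that $\mathcal O(D_0)$ is then positive.
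Lastly, (4)$\Rightarrow$(1) follows from Theorem \ref{kodaira}(a) and Lemma \ref{whitney}.
\end{proof}

\subsection{A separable manifold that is not an orbit in a Stein space}

\begin{proof}[Proof of Theorem \ref{example}]
We write the affine map $p\mapsto Ap+(z,w)$ of $\mathbb C^2$, where $A\in SL(2,\mathbb C)$, as $(A,z,w)\in G$.
Put
\[
    U_s:=\begin{pmatrix}1&0\\ s&1\end{pmatrix},\qquad N:=\{(U_s,z,w)\ |\ s,z,w\in\mathbb C\},\qquad \gamma:=(U_1,2i,i).
\]
The element $\gamma$ normalizes the group $\mathbb Z^2$ of integral translations, and we let $\Gamma:=\mathbb Z^2\rtimes\langle\gamma\rangle\subset N$.
Left multiplication by the powers of $\gamma$ is given by
\begin{equation}\label{gamma}
    \gamma^m\cdot(A,z,w)\;=\;(U_mA,\ z+2im,\ w+mz+im^2),
\end{equation}
which shows that $\Gamma$ is discrete.
By inversion we identify $G/\Gamma$ with $X:=\Gamma\backslash G$, on which $G$ acts from the right.
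The first row of $A$ identifies $N\backslash G$ with $\mathbb C^2\setminus\{0\}$.

\medskip
\emph{Step A: $X$ is holomorphically separable.}
The function
\[
    h\;:=\;|e^{2\pi iw}|^2\bigl(1+|e^{2\pi iz}|^2+\|A\|^2\bigr),
\]
with the Euclidean norm of $A$, is $\mathbb Z^2$-invariant.
It is the squared norm of a holomorphic immersion and so is strictly plurisubharmonic.
By (\ref{gamma}), $h\circ\gamma^m$ is locally $O(e^{-4\pi m^2+C|m|})$.
Hence $\sum_{m\in\mathbb Z}h\circ\gamma^m$ is a locally uniformly convergent sum of squared moduli of holomorphic functions.
It is a smooth strictly plurisubharmonic function on $X$, and Theorem \ref{main} applies.

\medskip
\emph{Step B: The holomorphic functions on $X$.}
Expand $f\in\mathcal O(X)$ as $f=\sum c_{k,l}(A)e^{2\pi i(kw+lz)}$ with $k,l\in\mathbb Z$.
We claim that $c_{k,l}=0$ if $k<0$, that $c_{0,l}=0$ if $l\neq0$, and that $c_{0,0}(U_sA)$ does not depend on $s$.
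These are closed conditions on $f$.
By the Peter--Weyl theorem we may therefore assume that the right translates of $f$ under $SU(2)$ span a finite dimensional space.
Then all $c_{k,l}$ are regular functions on $SL(2,\mathbb C)$.
Invariance under (\ref{gamma}) means that
\[
     c_{k,l}(U_mA)\;=\;e^{2\pi(km^2+2lm)}\,c_{k,l+km}(A)\qquad(m\in\mathbb Z).
\]
For fixed $A$ the left side is a polynomial in $m$, while the Fourier coefficients $c_{k,l+km}(A)$ are bounded.
If $k<0$, or if $k=0$ and $l\ne0$, the right side tends to zero as $m\to+\infty$ or as $m\to-\infty$, so the polynomial vanishes.
If $k=l=0$, the polynomial is constant.
This proves the claim.

\medskip
\emph{Step C: Equivariant maps.}
Let $\phi:X\to Z$ be equivariant and holomorphic.
Its restriction to $\Gamma\backslash N$ lifts to a holomorphic map $\Phi(s,z,\zeta)$ on $\mathbb C^2\times\mathbb C^*$, where $\zeta:=e^{2\pi iw}$.
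We must show that $\Phi$ is constant.
By Step B, for every $f\in\mathcal O(Z)$ the function $f\circ\Phi$ extends holomorphically to $\mathbb C^3$ and is constant on $\{\zeta=0\}$.
The space $Z$ admits a proper injective holomorphic map into some $\mathbb C^m$ \cite{Nar60}.
Therefore $\Phi$ extends continuously, and hence holomorphically, to $\mathbb C^3$, and it maps $\{\zeta=0\}$ to a single point $y$.
The element $(U_{s'},z',w')\in N$ acts by
\[
     (s,z,\zeta)\;\longmapsto\;\bigl(s+s',\ z+z',\ e^{2\pi i(w'+sz')}\zeta\bigr).
\]
This action extends to $\mathbb C^3$ and preserves $\{\zeta=0\}$, so $N$ fixes $y$.

\medskip
Suppose $\Phi$ is not constant.
Let $\mathcal I\subset\mathcal O(Z)$ be the ideal of $y$, and let $k\ge1$ be the least order of vanishing along $\{\zeta=0\}$ of the functions $f\circ\Phi$, $f\in\mathcal I$.
The image $E$ of $\mathcal I$ in $\zeta^k\mathcal O(\mathbb C^3)/\zeta^{k+1}\mathcal O(\mathbb C^3)$ is a non-zero $N$-module.
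By Cartan's Theorem A, $\mathcal I$ generates the maximal ideal $\mathfrak m_y$ of the local ring at $y$.
So if the germ of $f\in\mathcal I$ lies in $\mathfrak m_y^2$, then $f\circ\Phi$ vanishes to order at least $2k$ along $\{\zeta=0\}$, and $f$ has image zero in $E$.
It follows that $\dim E\le\dim\mathfrak m_y/\mathfrak m_y^2<\infty$.
For $t\in\mathbb C$ the element $(U_0,0,t)$ acts on $E$ as the scalar $e^{2\pi ikt}$.
But this element is a commutator in $N$, so its determinant $e^{2\pi ikt\dim E}$ equals one for all $t$, which is absurd.
Thus $\phi$ is constant on $\Gamma\backslash N$, and by equivariance it factors through $N\backslash G$.
\end{proof}

\end{document}
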